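\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\wh}{\widehat}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\title{Surface groups and right-angled Kleinian groups are profinitely rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every cocompact Fuchsian group, and every lattice commensurable with the reflection group of a compact right-angled polyhedron in $\mathbb{H}^3$, is determined by its finite quotients among all finitely generated residually finite groups. In dimension three this gives infinitely many commensurability classes of profinitely rigid lattices.
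\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

Write $\wh\Gamma$ for the profinite completion of a group $\Gamma$. A finitely generated residually finite group $\Gamma$ is called {\em profinitely rigid} if no other finitely generated residually finite group has completion $\wh\Gamma$. Which lattices are profinitely rigid is a central problem of the subject \cite{Re}. Cheetham-West, Lubotzky, Reid and Spitler \cite{CLRS} showed that the completion of an $S$-arithmetic lattice need not even decide whether the lattice has Property FA. They ended by discussing how far the method of \cite{BMRS}, which produced the first profinitely rigid Kleinian lattices, can be pushed. That method starts from rigidity of representations, so it says nothing about a lattice with deformations, such as a surface group. We give a different method, which draws on the actions of finite index subgroups on trees. Our main results are the following.

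\begin{theorem}
\label{main}
Let $W$ be the group generated by the reflections in the faces of a compact right-angled polyhedron in $\mathbb{H}^3$. Then every lattice in $\mathrm{Isom}(\mathbb{H}^3)$ commensurable with $W$ is profinitely rigid.
\end{theorem}

\begin{theorem}
\label{fuchsian}
Every cocompact Fuchsian group is profinitely rigid. In particular, so is the fundamental group of every closed orientable surface of genus at least two.
\end{theorem}

For $n\geq 5$ the right-angled L\"obell polyhedron, with two $n$-gonal faces and $2n$ pentagonal faces, has a rotational symmetry of order $n$. The invariant trace field of its commensurability class therefore contains $\cos(2\pi/n)$. These fields have unbounded degree, and we obtain:

\begin{corollary}
\label{classes}
There are infinitely many commensurability classes of cocompact lattices in $\PSL(2,\C)$ all of whose members are profinitely rigid. For these lattices, in contrast with \cite{CLRS}, the profinite completion decides Property FA.
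\end{corollary}

\noindent We comment on earlier work and on the scope of these results.

\begin{enumerate}
\item The absolute results of \cite{BMRS}, \cite{BMRS2} and \cite{CW} concern particular lattices with very few representations. Results for large families have needed a hypothesis on the competing group. Surface groups were known to be rigid among lattices in connected Lie groups \cite{BCR}, among limit groups \cite{Wi}, and among groups of cohomological dimension two with vanishing second $\ell^2$-Betti number \cite{JM}. For Kleinian lattices, after the almost rigidity theorem of Liu \cite{Liu}, Xu \cite{Xu} recently proved that {\em a finitely generated group which is virtually a lattice in $\PSL(2,\C)$ is profinitely rigid among finitely generated virtually $3$-manifold groups}.
\item What we prove in dimension three is that the competing group is forced to be virtually a $3$-manifold group (Theorem \ref{bundle}). Xu's theorem is used once, to pass from this to Theorem \ref{main}. It plays no role in Theorem \ref{fuchsian}.
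\item We do not settle the questions of \cite{CLRS} about $\SL(2,\Z[\frac1p])$ and $\SL(3,\Z[\frac1p])$, and we do not reach all cocompact Kleinian lattices. For the latter, our argument leaves a single question about finite covers of $3$-manifolds; see \S\ref{final}.
\end{enumerate}

The proof of Theorem \ref{main} goes as follows. If $\wh\Lambda\cong\wh\Gamma$, then a large quotient of a finite index subgroup of $\Lambda$ is RFRS (\S\ref{groups}), so by a theorem of Kielak it virtually maps to $\Z$ with finitely generated kernel. We match this map with a fibration of a cover of $\mathbb{H}^3/\Gamma$ (\S\ref{classesH1}), and recognize the kernel as a surface group (\S\ref{surfaces}). The Hopf property of profinite groups then shows that nothing was lost in passing to the quotient (\S\ref{finish}).

\section{The groups}
\label{groups}

\subsection{The rational series}
\label{series}
Let $G$ be finitely generated. Put $G_0=G$, and let $G_{i+1}$ be the intersection of the kernels of all composites $G_i\to\Z\to\Z/(i+2)!\,\Z$. We call $(G_i)$ the {\em rational series} of $G$; it is a variant of series used in \cite{Ag1} and \cite{KS}. Each $G/G_i$ is finite and solvable, and every homomorphism $G\to H$ maps $G_i$ into $H_i$. The subgroup $G_{i+1}$ is read off from the abelianization of $\wh{G_i}$ modulo torsion, so an isomorphism of profinite completions matches the rational series. We shall need groups that satisfy the following condition.
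\begin{enumerate}
\item[(R)] {\em Every finite solvable quotient of $G$ factors through some $G/G_i$.}
\end{enumerate}

\begin{lemma}
\label{racg}
Every finite index subgroup of a finitely generated right-angled Coxeter group $W$ contains a finite index subgroup satisfying {\rm (R)}.
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the set of Coxeter generators. For $T\subset\mathcal S$ let $W_T=\langle T\rangle$, and let $\rho_T:W\to W_T$ be the retraction killing $\mathcal S\setminus T$. Call $U\le W$ {\em stable} if it is torsion-free, normal, of finite index, and $\rho_T(U)\le U$ for all $T$. Every finite index subgroup of $W$ contains a torsion-free fully invariant subgroup of finite index, and this is stable. If $U$ is stable, then $U\cap W_T$ is stable in $W_T$ and is a retract of $U$. Hence $U_i\cap W_T=(U\cap W_T)_i$ for all $i$.

We claim that for stable $U$, every homomorphism $z:U_i\to\Z/n\Z$ vanishes on some $U_j$. This implies (R): if the image of $U_i$ in a finite solvable quotient is non-trivial, then the image of some $U_j$ is strictly smaller.

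We induct on $|\mathcal S|$. If all generators commute then $U=1$. Otherwise choose non-commuting $s,s'$, and put $T=\mathcal S\setminus\{s\}$ and $T'=\mathcal S\setminus\{s'\}$. Then $W=W_T*_{W_{T\cap T'}}W_{T'}$. The homomorphism $z$ has finitely many $W$-conjugates. By induction, for large $j$ they all vanish on $U_j\cap W_T$ and on $U_j\cap W_{T'}$. So $z$ kills every vertex stabilizer of $U_j$ in the Bass--Serre tree, and $z|_{U_j}$ factors through the fundamental group of the quotient graph. That group is free, so $z|_{U_j}$ lifts to a homomorphism to $\Z$. It follows that $z$ vanishes on $U_{k+1}$ once $k\geq\max(j,n)$.
\end{proof}

\subsection{RFRS groups}
\label{rfrs}
Following Agol \cite{Ag1}, an {\em RFRS chain} in a group $G$ is a descending chain $G=G_0\ge G_1\ge\cdots$ of finite index normal subgroups, with trivial intersection, such that $G_{i+1}$ contains the kernel of $G_i\to H_1(G_i;\Q)$. A group with such a chain is called RFRS. For a countable RFRS group, $\Q G$ embeds in the Linnell division ring $\D(G)$, and $b_k^{(2)}(G)=\dim H_k(G;\D(G))$; see \cite{Ki}. We use two properties of this ring.
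\begin{enumerate}
\item[(D1)] For $L\le G$, multiplication $\D(L)\otimes_{\Q L}\Q G\to\D(G)$ is injective. If $L$ is the kernel of an epimorphism $G\to\Z$, the image is a twisted Laurent polynomial ring over $\D(L)$, and $\D(G)$ is its Ore ring of fractions \cite{Ki,Ja}.
\item[(D2)] The rank over $\D(G)$ of a matrix over $\Q G$ is at least the rank of its image under the augmentation. This is a case of the universality of $\D(G)$, proved by Jaikin-Zapirain \cite{Ja}.
\end{enumerate}
Applied to a Fox Jacobian, (D2) gives $b_1^{(2)}(G)\le b_1(G)$ for finitely generated RFRS groups.

By a {\em finite complex} over a ring we mean a bounded complex of finitely generated free modules. A complex over $\Q G$ is {\em finitely dominated over} $L\le G$ if it is chain homotopy equivalent over $\Q L$ to a bounded complex of finitely generated projective modules. Its lowest non-zero homology module is then finitely presented over $\Q L$.

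\begin{theorem}[Kielak]
\label{kielak}
Let $G\neq1$ be a finitely generated group with an RFRS chain $(G_i)$.
\begin{enumerate}
\item Let $C,C'$ be finite complexes over $\Q G$ that become acyclic over $\D(G)$. Then for some $i$ there is an epimorphism $\psi:G_i\to\Z$ such that $C$ and $C'$ are finitely dominated over $\ker\psi$.
\item If $b_1^{(2)}(G)=0$, then for some $i$ there is an open set in $H^1(G_i;\R)$ whose closure contains $H^1(G;\R)$, and in which every non-zero rational class has finitely generated kernel.
\end{enumerate}
\end{theorem}

Both parts come from \cite[Theorem 5.2]{Ki}. That theorem gives an antipodally symmetric open set as in (2) on which Novikov homology vanishes, and the finite index subgroup produced by its proof is a term of the given chain. Part (2) then follows from Sikorav's theorem, as in \cite{Ki}. Part (1) follows, on taking the complex $C\oplus C'$, from Ranicki's criterion for finite domination in the form proved in \cite{HS}.

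The next lemma is the source of finiteness in our arguments. It should be compared with the theorems of Kielak--Linton \cite{KL} and Fisher \cite{Fi} on virtually free-by-cyclic groups. Here nothing is assumed about cohomological dimension.

\begin{lemma}
\label{split}
In Theorem {\rm\ref{kielak}(1)} one can arrange in addition that $L=\ker\psi$ is the free product of a finitely generated group and a free group.
\end{lemma}

\begin{proof}
Let $Y$ be a finite generating set of $G$, and let $I\subset\Q G$ be the augmentation ideal. Choose $Y_0\subset Y$ so that the elements $1\otimes(y-1)$, $y\in Y_0$, form a basis of $\D(G)\otimes_{\Q G}I$. The finitely generated module
$$J=I\Big/\sum_{y\in Y_0}\Q G\,(y-1)$$
satisfies $\D(G)\otimes_{\Q G} J=0$. It is therefore a quotient of the cokernel of a square matrix over $\Q G$ that is invertible over $\D(G)$. Include this matrix, as a two-term complex, when applying Theorem \ref{kielak}(1). Then $J$ is finitely generated over $\Q L$.

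In the Cayley graph of $G$ the edge from $g$ to $gy$ has boundary $g(y-1)$. So we can add finitely many $L$-orbits of edges to the edges labelled by $Y_0$, and obtain an $L$-invariant subgraph $\mathcal X$ whose edge boundaries span $I$. Thus $\mathcal X$ is connected and contains every vertex. Let $Z$ be the kernel of
$$\partial:\D(L)\otimes_{\Q L}C_1(\mathcal X;\Q)\longrightarrow\D(L)\otimes_{\Q L}I .$$
The edges labelled by $Y_0$ span a subspace $\D(L)\otimes_{\Q L}(\Q G)^{Y_0}$ of finite codimension in the source. By (D1) and the choice of $Y_0$, this subspace injects into $\D(G)^{Y_0}\cong\D(G)\otimes_{\Q G}I$. That injection factors through $\partial$. Hence $Z$ is finite dimensional over $\D(L)$, and so it is supported on finitely many $L$-orbits of edges.

The free $\Q L$-module $C_1(\mathcal X;\Q)$ embeds in the source of $\partial$, and every cycle of $\mathcal X$ lands in $Z$. So an edge outside those finitely many orbits lies on no circuit, and separates $\mathcal X$. Take a finite connected subgraph $\mathcal Y$ of $L\backslash\mathcal X$ containing the exceptional orbits, and collapse each component of its preimage to a point. The result is a tree on which $L$ acts with trivial edge stabilizers. One orbit of vertices has as stabilizer the image of $\pi_1\mathcal Y$, and all other vertex stabilizers are trivial.
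\end{proof}

\section{Recognizing surface groups}
\label{surfaces}

In this section $S$ is the fundamental group of a closed orientable surface of genus at least two. The pro-$2$ completion of a group $G$ is written $G_{\hat2}$.

\begin{proposition}
\label{recognize}
Let $N$ be finitely generated and residually a finite $2$-group. Suppose that there is a continuous epimorphism $\theta:\wh S\to\wh N$ which induces an isomorphism $S_{\hat2}\to N_{\hat2}$. Then $N\cong S$, and $\theta$ is an isomorphism.
\end{proposition}

We keep these hypotheses until the proposition is proved, and regard $N$ as a subgroup of $S_{\hat2}$. In this section, put $N_0=N$ and $N_{i+1}=[N_i,N_i]N_i^2$. The pro-$2$ completion of $N_i$ is open in $S_{\hat2}$, so it is the pro-$2$ completion of a finite index subgroup of $S$, and $N_i$ again satisfies the hypotheses. In particular $H_1(N_i;\Z)$ has no $2$-torsion. Therefore $(N_i)$ is an RFRS chain.

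\subsection{Kernels of maps to $\Z$}

\begin{lemma}
\label{normalizer}
Let $\psi:N_i\to\Z$ be an epimorphism. No non-trivial finitely generated subgroup of $\ker\psi$ is normalized by an element of $N_i\setminus\ker\psi$.
\end{lemma}

\begin{proof}
Suppose that $s$ normalizes such a subgroup $B$, with $\psi(s)\ne0$. Let $H$ be the closure of $\langle B,s\rangle$ in $S_{\hat2}$. The map $\psi$ extends continuously to $H$, with image isomorphic to $\Z_2$ and kernel $\overline B\neq1$. So $H$ is not procyclic, and it has open subgroups of arbitrarily large index with a bounded number of generators. But a closed subgroup of $S_{\hat2}$ is either free pro-$2$ or open \cite[I.4.5]{Se}. In both cases the number of generators of an open subgroup of $H$ grows linearly with the index.
\end{proof}

\begin{lemma}
\label{free}
Let $C$ be a finite complex over $\Q N$ that becomes acyclic over $\D(N)$. For some $i$ there is an epimorphism $\psi:N_i\to\Z$, with kernel $L$, such that:
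\begin{enumerate}
\item $C$ is finitely dominated over $L$;
\item $L$ is free;
\item every $\Q N_i$-module that is finitely presented over $\Q L$ is free over $\Q L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\psi$ from Lemma \ref{split}, so that (1) holds, and choose $t\in N_i$ with $\psi(t)=1$. By Grushko's theorem $L=B_1*\cdots*B_k*F$, where $F$ is free and the $B_j$ are non-trivial, finitely generated, freely indecomposable and not infinite cyclic. By Kurosh's theorem $t$ permutes the $L$-conjugacy classes of the $B_j$. If $k>0$, then some $\ell t^r$ with $\ell\in L$ and $r>0$ normalizes $B_1$, against Lemma \ref{normalizer}. This proves (2).

Let $H$ be a module as in (3). A finite presentation involves finitely many basis elements of $L$, so $H$ is induced from a finitely generated free factor $L_0$ of $L$. Since $t$ acts on $H$, it is also induced from $t^jL_0t^{-j}$ for every $j$. Put $\Omega_j=L/t^jL_0t^{-j}$. Then $H$ is a direct summand of $\Q[\Omega_j]\otimes_\Q H$, with the diagonal action of $L$. Iterating, $H$ is a direct summand of
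$$\Q[\Omega_0\times\cdots\times\Omega_n]\otimes_\Q H$$
for every $n$. It is enough to find $n$ for which $L$ acts freely on $\Omega_0\times\cdots\times\Omega_n$. For then $H$ is projective, and projective modules over $\Q L$ are free.

Call the point stabilizers in this product the stabilizers of level $n$. By Kurosh's theorem and induction, they are finitely generated and fall into finitely many conjugacy classes. Moreover, each stabilizer of level $n+1$ is a free factor of a stabilizer of level $n$, and also of the $t$-conjugate of a stabilizer of level $n$. So the largest rank of a stabilizer is eventually a constant $r$. Let $\mathcal F_n$ be the finite set of conjugacy classes of stabilizers of level $n$ and rank $r$. A free factor of full rank is the whole group, so for large $n$ we have
$$\emptyset\neq\mathcal F_{n+1}\subset\mathcal F_n\cap t\mathcal F_nt^{-1}.$$
Hence $\mathcal F_n$ is eventually constant and invariant under $t$. Lemma \ref{normalizer} now forces $r=0$.
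\end{proof}

\subsection{Duality}
The remaining step is close in spirit to the work of Jaikin-Zapirain and Morales \cite{JM}, whose hypotheses we have now essentially reached. We give a direct argument.

\begin{proof}[Proof of Proposition \ref{recognize}]
It suffices to show that some $N_i$ is virtually the fundamental group of a closed surface. Indeed, $N$ is torsion-free, as $S_{\hat2}$ is, so $N$ is then itself such a group \cite{EM}. Since $H_1(N;\Z_2)\cong H_1(S;\Z_2)$ we get $N\cong S$. Finally $\theta$ is injective because finitely generated profinite groups are Hopfian.

By Lemma \ref{free} with $C=0$, we may therefore assume that $N=L\rtimes\Z$ with $L$ free. By Feighn--Handel \cite{FH}, $N$ has a finite $2$-dimensional classifying space $X$. Shapiro's lemma gives
$$H_2(N;\D(L)\otimes_{\Q L}\Q N)=H_2(L;\D(L))=0,$$
so $b_2^{(2)}(N)=0$ by (D1) and the flatness of Ore localization. L\"uck approximation \cite{Lu} along $(N_i)$ gives $b_1^{(2)}(N)=-\chi(S)$. Thus $\chi(N)=\chi(S)$.

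Let $N'\le N$ be any subgroup of finite index. Let $S'\le S$ be the subgroup, of the same index, with $\wh{S'}=\theta^{-1}(\wh{N'})$. Then $\chi(N')=\chi(S')$, so
$$b_2(N')=1-\big(b_1(S')-b_1(N')\big).$$
Also $H_1(S';\wh\Z)$ maps onto $H_1(N';\wh\Z)$, so $b_1(N')\le b_1(S')$. Equality holds for $N'=N$. Hence $b_2(N)=1$, and $b_2(N')\ge1$ by transfer. It follows that $H_2(N';\Z)\cong\Z$, and that $H_1(S';\wh\Z)\to H_1(N';\wh\Z)$ is an isomorphism. In particular $H_1(N';\Z)$ is torsion-free.

For $n\geq 1$ consider the natural maps
$$H^k(N';\Z/n\Z)\longleftarrow H^k(\wh{N'};\Z/n\Z)\longrightarrow H^k(S';\Z/n\Z).$$
They are bijective for $k=1$. For $k=2$ the left map is injective, as it is for every group, and its target has order $n$. The right map is onto, because $H^2(S';\Z/n\Z)$ is generated by a cup product. So both maps are bijective for $k=2$ as well. They respect cup products and restriction to subgroups.

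Let $z$ and $z'$ generate $H_2(N;\Z)$ and $H_2(N';\Z)$. Letting $n$ vary, we conclude that the cup product pairing on $H^1(N';\Z)$ is unimodular, and that $z'$ maps to $\pm[N:N']z$. So the transfer of $z$ is $\pm z'$, and cap product with it is an isomorphism $H^k(N';\Z)\to H_{2-k}(N';\Z)$ for all $k$.

Let $P_*$ be the cellular chain complex of $\widetilde X$. Let $C$ be the mapping cone of the chain map
$$\cap\,z:\Hom_{\Z N}(P_{2-*},\Z N)\longrightarrow P_* .$$
This is a finite complex over $\Z N$, and we have just shown that
\begin{equation}
\label{acyclic}
\Z\otimes_{\Z N'}C\ \text{ is acyclic for every finite index subgroup } N'\le N.
\end{equation}
We claim that $C_\Q=\Q\otimes_\Z C$ is acyclic. By \eqref{acyclic} and (D2) it becomes acyclic over $\D(N)$. Apply Lemma \ref{free} to $C_\Q$, and write $L$ now for the kernel of the resulting map $\psi:N_i\to\Z$. If $C_\Q$ is not acyclic, its lowest non-zero homology module is finitely presented over $\Q L$, hence free. This module then has non-zero coinvariants, so $\Z\otimes_{\Z L}C$ is not acyclic.

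Now $\Z\otimes_{\Z L}C$ is a finite complex over $\Z[t^{\pm1}]$. Its lowest non-zero homology module survives modulo some maximal ideal, and hence modulo $t^m-1$ for some $m\geq1$. This contradicts \eqref{acyclic} for $N'=\psi^{-1}(m\Z)$, and proves the claim.

Thus $H^2(N;\Q N)\cong H_0(\widetilde X;\Q)=\Q$. By a theorem of Bowditch \cite{Bow}, a finitely presented group with this property is virtually a closed surface group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fuchsian}]
Let $\Gamma$ be a cocompact Fuchsian group, and let $\Lambda$ be finitely generated and residually finite with $\wh\Lambda\cong\wh\Gamma$. Choose a normal surface subgroup $S$ of finite index in $\Gamma$, and let $\Lambda'\le\Lambda$ correspond to it. The image $N$ of $\Lambda'$ in $S_{\hat2}$ satisfies the hypotheses of Proposition \ref{recognize}, with $\theta$ the map $\wh S=\wh{\Lambda'}\to\wh N$. So $\theta$ is injective, and $\Lambda'\cong N\cong S$.

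The finite group $\Gamma/S=\Lambda/\Lambda'$ acts faithfully on $H^1(\wh S;\Z/3\Z)$ and trivially on $H^2(\wh S;\Z/3\Z)$. These are the cohomology groups of both $S$ and $\Lambda'$. Hence $\Lambda/\Lambda'$ embeds in the orientation-preserving mapping class group, and $\Lambda$ is a cocompact Fuchsian group by Nielsen realization \cite{Ke}. Fuchsian groups are distinguished from one another by their completions \cite{BCR}, so $\Lambda\cong\Gamma$.
\end{proof}

\section{Integral cohomology classes}
\label{classesH1}

Let $M$ be a closed orientable hyperbolic $3$-manifold that fibres over the circle, and let $\Gamma=\pi_1M$. Let $\Lambda$ be any finitely generated group, and fix an identification $\wh\Lambda=\wh\Gamma$. We write $\Gamma'=\pi_1M'$ and $\Lambda'$ for corresponding finite index subgroups. Both $H^1(\Gamma';\Z)$ and $H^1(\Lambda';\Z)$ are subgroups of $\Hom(\wh{\Gamma'},\wh\Z)$, and a basis of either is a $\wh\Z$-basis of this module.

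\begin{proposition}
\label{regular}
For each $\Gamma'$ there is $\mu\in\wh\Z^\times$ with $H^1(\Lambda';\Z)=\mu\,H^1(\Gamma';\Z)$.
\end{proposition}

When $\Lambda$ is also a hyperbolic $3$-manifold group, this is a theorem of Liu \cite{Liu}. We borrow from him the idea of specializing matrix coefficients and following the fibred cones. The argument below needs geometry on one side only.

An additive map $\epsilon:\wh\Z\to\Q$ defines a linear map $\epsilon_*:H^1(\Lambda';\Q)\to H^1(\Gamma';\Q)$, which sends an integral class $\varphi$ to $\epsilon\circ\wh\varphi|_{\Gamma'}$. A second additive map $\delta$ defines $\delta^*:H^1(\Gamma';\Q)\to H^1(\Lambda';\Q)$ in the same way. Fix $\epsilon$ and $\delta$, and put $T=\epsilon_*\delta^*$. This operator acts on the first cohomology of every finite cover of $M$, and it commutes with pull-back. We shall show that $T$ is scalar.

Recall from \cite{Th} that the unit ball of the Thurston norm on $H^1(M';\R)$ is a rational polytope. A rational class is fibred if and only if it lies in one of the {\em fibred cones}, which are the open cones on certain top-dimensional faces. We count $0$ as non-fibred.

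\begin{lemma}
\label{rays}
Every extremal ray of the closure of a fibred cone of $M'$ is spanned by an eigenvector of $T$.
\end{lemma}

\begin{proof}
For a finitely generated group $G$ with $b_1(G)>0$, the set
$$\mathcal V(G)=\{\rho\in\Hom(G,\C^\times): H^1(G;\C_\rho)\ne0\}$$
is Zariski closed. Its points of finite order are determined by $\wh G$. Indeed, if $\rho$ has finite order then $b_1(\ker\rho)$ is the sum of the dimensions of $H^1$ over the powers of $\rho$, and Galois conjugate characters contribute equally; so one can induct on the order. Recall also that the Zariski closure of a group of characters consists of all characters that are trivial on its common kernel.

We first show that if $\alpha\in H^1(M';\Z)$ is non-fibred, then so is $\alpha+sT\alpha$ for all $s\in\Q$. We may assume $\alpha\ne0$. By the vanishing theorem of Friedl and Vidussi \cite{FV}, some twisted Alexander polynomial of $\alpha$, associated with a finite quotient, is zero. That is, there is a finite index subgroup $\Gamma''\le\Gamma'$ with $\zeta^\alpha\in\mathcal V(\Gamma'')$ for all $\zeta\in\C^\times$.

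View the characters $\zeta^\alpha$, for $\zeta$ a root of unity, as characters of $\Lambda''$. Their Zariski closure is a subgroup contained in $\mathcal V(\Lambda'')$. It contains every $\zeta^\varphi$, where $\varphi$ is a fixed integral class that is a positive multiple of $\delta^*\alpha$. View the torsion of this subgroup as a group of characters of $\Gamma''$, and take the Zariski closure again. We find that $\mathcal V(\Gamma'')$ contains every character that is trivial on $\Gamma''\cap\ker\wh\alpha\cap\ker\wh\varphi$. In particular it contains $\zeta^\beta$ for all $\zeta\in\C^\times$, whenever $\beta$ is an integral class proportional to $\alpha+sT\alpha$. For a fibred class $\beta$ this can happen for only finitely many $\zeta$. So $\alpha+sT\alpha$ is non-fibred.

Rational points are dense in the complement of the fibred cones, so $1+sT$ maps this complement into itself for all real $s$. Let $\mathcal C$ be a fibred cone. For small $|s|$, continuity now gives $(1+sT)^{-1}\mathcal C\subset\mathcal C$. If $v$ spans an extremal ray of $\overline{\mathcal C}$, then $v-sTv+O(s^2)\in\overline{\mathcal C}$ for $s$ of both signs. So every linear functional that is non-negative on $\overline{\mathcal C}$ and zero on $v$ vanishes on $Tv$. As $\overline{\mathcal C}$ is polyhedral, $Tv\in\R v$.
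\end{proof}

Consequently $T$ is diagonalizable, and the projection to each eigenspace preserves the closure of each fibred cone.

\begin{lemma}
\label{components}
Let $\Sigma\subset M'$ be a norm-minimizing surface without sphere or torus components. Suppose that its class lies in the closure of a fibred cone and in the $\lambda$-eigenspace of $T$. Then the same is true of each component of the preimage of $\Sigma$ in any finite cover.
\end{lemma}

\begin{proof}
The preimage is norm-minimizing \cite{Ga}, and its class $\alpha$ lies in the closure of a fibred cone $\mathcal C$ of the cover. Write $\alpha=\sum\beta_k$, where the $\beta_k$ are the classes of the components. The norm is additive on this sum. There is a linear functional that is bounded above by the norm and equals it exactly on $\overline{\mathcal C}$, so every $\beta_k$ lies in $\overline{\mathcal C}$. The projections of the $\beta_k$ to any other eigenspace lie in $\overline{\mathcal C}$ and sum to zero. Since $\overline{\mathcal C}$ contains no line, they all vanish.
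\end{proof}

The homomorphism used in the next proof is a form of the canonical completion of Haglund and Wise \cite{HW}.

\begin{lemma}
\label{common}
Let $\Sigma_1,\Sigma_2\subset M'$ be connected, non-separating, incompressible surfaces, neither of which is a fibre. In some finite cover of $M'$ there is a non-zero cohomology class which is a linear combination of components of the preimage of $\Sigma_1$, and also of components of the preimage of $\Sigma_2$.
\end{lemma}

\begin{proof}
Let $X$ be $M'$ cut along $\Sigma_1$. Both surfaces are quasi-Fuchsian by the theorem of Bonahon and Thurston \cite{Bon}. So $H=\pi_1X$ and $E=\pi_1\Sigma_2$ are quasiconvex subgroups of infinite index, and their limit sets are proper subsets of the sphere. Let $\widetilde X$ and $\widetilde\Sigma_2$ be the lifts to $\mathbb{H}^3$ that they stabilize. Choose $g\in\Gamma'$ with attracting point outside the limit set of $H$ and repelling point outside that of $E$. For large $k$ we have $g^k\widetilde\Sigma_2\cap\widetilde X=\emptyset$.

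The elements $h$ with $h\widetilde\Sigma_2\cap\widetilde X\ne\emptyset$ form a finite union of double cosets $HdE$. This union is closed in the profinite topology, by \cite{Ag2} and \cite{Mi}. So in some finite regular cover $M''$, some lift of $X$ is disjoint from some component of the preimage of $\Sigma_2$. Using deck transformations, {\em every} lift of $X$ to $M''$ misses some component of that preimage.

Let $\mathcal G$ be the directed graph dual to the preimage of $\Sigma_2$ in $M''$, and let $n$ be its number of edges. The lifts of $X$ cover $M''$, so $n\geq2$. The deck group is transitive on vertices and on edges, so in-degrees equal out-degrees, and $\mathcal G$ has an Euler circuit $e_1\cdots e_n$. Let $s_1,\dots,s_n$ be the Coxeter generators of the affine Weyl group of type $\widetilde A_{n-1}$. Sending $e_k^{\pm1}$ to $s_k$ defines a homomorphism $f$ from $\pi_1M''$ to this group, which factors through $\pi_1\mathcal G$.

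The image of $f$ is infinite, because $s_1\cdots s_n$ has infinite order. The fundamental group of each lift of $X$ has finite image, because any $n-1$ of the $s_k$ generate a finite group. Pass to the cover corresponding to the preimage of the translation subgroup, and let $\beta$ be a non-zero coordinate of $f$. Then $\beta$ vanishes on every component of the complement of the preimage of $\Sigma_j$, for $j=1$ and for $j=2$. The lemma follows by Mayer--Vietoris.
\end{proof}

\begin{proof}[Proof of Proposition \ref{regular}]
Suppose that $T$ is not scalar on $H^1(M';\Q)$, and let $\mathcal C$ be a fibred cone. By Lemma \ref{rays}, two extremal rays of $\overline{\mathcal C}$ have eigenvalues $\lambda_1\ne\lambda_2$. Take norm-minimizing surfaces for integral classes on these rays, and choose a component $\Sigma_j$ of each. By Lemma \ref{components}, the class of $\Sigma_j$ is a $\lambda_j$-eigenvector in $\overline{\mathcal C}$. An interior point of $\mathcal C$ has non-zero projection to every eigenspace, so $\Sigma_j$ is not a fibre. By Lemma \ref{components} again, the non-zero class given by Lemma \ref{common} lies in both eigenspaces. This is absurd, so $T$ is scalar for all $\epsilon$ and $\delta$.

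Let $A\in\mathrm{GL}(b,\wh\Z)$ express a basis of $H^1(\Lambda';\Z)$ in terms of a basis of $H^1(\Gamma';\Z)$. The matrices of $\epsilon_*$ and $\delta^*$ are $\epsilon(A)$ and $\delta(A^{-1})$, computed entrywise. Write $A^{-1}=\sum a_kA_k$, with rational matrices $A_k$ and $\Q$-linearly independent $a_k\in\wh\Z$. The polynomial $\det(\sum x_kA_k)$ is non-zero, and the numbers $\delta(a_k)$ can be prescribed freely. So $\delta(A^{-1})$ is invertible for some $\delta$.

It follows that all the matrices $\epsilon(A)$ are multiples of one rational matrix. Hence $A=\mu A'$, where $A'$ is an integer matrix with coprime entries and $\mu\in\wh\Z$. As $\det A$ is a unit, $\mu\in\wh\Z^\times$ and $A'\in\mathrm{GL}(b,\Z)$.
\end{proof}

\section{Completing the proof of Theorem \ref{main}}
\label{finish}

\begin{theorem}
\label{bundle}
Let $M$ be a closed orientable hyperbolic $3$-manifold that fibres over the circle, and suppose that $\Gamma=\pi_1M$ satisfies {\rm (R)}. Let $\Lambda$ be a finitely generated residually finite group with $\wh\Lambda\cong\wh\Gamma$. Then $\Lambda$ has a finite index subgroup that is the fundamental group of a closed surface bundle over the circle.
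\end{theorem}

\begin{proof}
Identify $\wh\Lambda$ with $\wh\Gamma$. Let $(\Gamma_i)$ and $(\Lambda_i)$ be the rational series, which correspond to each other. Let $\mathcal K$ be the kernel of the map from $\wh\Gamma$ to its maximal prosolvable quotient. Then $\mathcal K$ has no non-trivial prosolvable quotient, and $\mathcal K=\bigcap\wh{\Gamma_i}$ by (R).

Put $K=\Lambda\cap\mathcal K$ and $G=\Lambda/K$. We have $K=\bigcap\Lambda_i$, and $K\le[\Lambda_i,\Lambda_i]$ for every $i$. So the groups $G_i=\Lambda_i/K$ form an RFRS chain in $G$, and $H_1(G_i;\Z)=H_1(\Lambda_i;\Z)$.

Let $\alpha_0:\Gamma\to\Z$ be a primitive fibred class, with kernel $S_0$. Since $\Gamma_i$ is an extension of $S_0\cap\Gamma_i$ by $\Z$, we have $b_1(\Gamma_i)\le1+b_1(S_0)\,[S_0:S_0\cap\Gamma_i]$. Also $[\Z:\alpha_0(\Gamma_i)]\to\infty$. By (D2),
$$b_1^{(2)}(G)=\frac{b_1^{(2)}(G_i)}{[G:G_i]}\le\frac{b_1(\Gamma_i)}{[\Gamma:\Gamma_i]}\longrightarrow0 .$$
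Thus $b_1^{(2)}(G)=0$. Fix $i$ as in Theorem \ref{kielak}(2).

By Proposition \ref{regular} there are $\mu\in\wh\Z^\times$ and an isomorphism
$$\Psi:H^1(\Lambda_i;\Z)\to H^1(\Gamma_i;\Z)\qquad\text{with}\qquad\wh\varphi=\mu\,\wh{\Psi\varphi}\ \text{ for all }\varphi.$$
The same proposition, applied to $\Gamma$, gives $\varphi_0\in H^1(\Lambda;\Z)$ that is a unit multiple of $\alpha_0$. Two non-zero integral classes that differ by a unit of $\wh\Z$ agree up to sign. So $\Psi$ takes the restriction of $\varphi_0$ to the restriction of $\pm\alpha_0$, which is fibred. Being fibred is an open condition. Theorem \ref{kielak}(2) therefore provides an epimorphism $\varphi:\Lambda_i\to\Z$, projectively close to $\varphi_0$, such that
\begin{enumerate}
\item $(\ker\varphi)/K$ is finitely generated;
\item $\alpha=\Psi\varphi$ is a primitive fibred class of $\Gamma_i$.
\end{enumerate}

Let $S=\ker\alpha$, a closed orientable surface group of genus at least two. Then $\wh{\Gamma_i}=\wh S\rtimes\wh\Z$, and the closure of $\ker\varphi$ is $\ker\wh\varphi=\ker\wh\alpha=\wh S$. Let $\mathcal R$ be the kernel of $\wh S\to S_{\hat2}$. It is normal in $\wh{\Gamma_i}$ with prosolvable quotient, so it contains $\mathcal K$. By (1), the image $N$ of $\ker\varphi$ in $S_{\hat2}$ is finitely generated.

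The image of $\Lambda_i$ in $\wh{\Gamma_i}/\mathcal R$ is $N\rtimes\Z$. As $N$ is finitely generated, this group has profinite completion $\wh N\rtimes\wh\Z$. Restricting the epimorphism $\wh{\Lambda_i}\to\wh N\rtimes\wh\Z$ to $\ker\wh\varphi$ gives an epimorphism $\theta:\wh S\to\wh N$. Its composite with $\wh N\to S_{\hat2}$ is the canonical projection, since the two maps agree on the dense subgroup $\ker\varphi$. Hence $\theta$ induces an isomorphism $S_{\hat2}\to N_{\hat2}$.

By Proposition \ref{recognize}, $N\cong S$ and $\theta$ is injective. Since $\Lambda$ is residually finite, $\ker\varphi$ embeds in $\wh S$, and so $\ker\varphi\to N$ is an isomorphism. Thus $\Lambda_i\cong S\rtimes\Z$. By the Dehn--Nielsen--Baer theorem this is the fundamental group of a surface bundle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Gamma$ be a lattice commensurable with $W$, and let $\Lambda$ be finitely generated and residually finite with $\wh\Lambda\cong\wh\Gamma$. By Agol \cite{Ag1}, $\Gamma$ and $W$ share a finite index subgroup that is the fundamental group of a closed orientable fibred $3$-manifold. By Lemma \ref{racg} we may take this subgroup to satisfy (R). Apply Theorem \ref{bundle} to it and to the corresponding subgroup of $\Lambda$. We find that $\Lambda$ is virtually a $3$-manifold group. The theorem of Xu \cite{Xu} stated in \S\ref{intro} now gives $\Lambda\cong\Gamma$.
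\end{proof}

\section{Final remarks}
\label{final}

The method uses virtual maps to $\Z$ throughout. It therefore cannot apply to $\SL(2,\Z[\frac1p])$ or $\SL(3,\Z[\frac1p])$, whose finite index subgroups all have finite abelianization. For non-uniform Kleinian lattices the fibre is a free group, and the duality argument of \S\ref{surfaces} would need a substitute.

For cocompact lattices in $\PSL(2,\C)$, right angles entered only through Lemma \ref{racg}. So by Theorem \ref{bundle} and \cite{Xu}, all such lattices are profinitely rigid if the following question has a positive answer.

\begin{question}
Does every closed hyperbolic $3$-manifold have a finite cover that fibres over the circle and whose fundamental group satisfies {\rm (R)}?
\end{question}

Condition (R) passes to retracts, and every such manifold group is virtually a retract of a finite index subgroup of a right-angled Coxeter group \cite{Ag2,HW}. We do not know whether that finite index subgroup can itself be chosen to satisfy (R).

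\end{document}
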